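\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\renewcommand{\P}{\mathcal P}
\renewcommand{\H}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}
\newcommand{\w}{\mathbf w}
\newcommand{\nb}{\mathsf b}
\newcommand{\nr}{\mathsf r}
\newcommand{\cor}{\operatorname{cor}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\begin{abstract}
We classify the Gibbs measures of the six-vertex model in the quadrant with domain wall boundary conditions, for all positive weights $a,b,c$. For $a<b+c$ the only Gibbs measure is frozen. For $a\ge b+c$ the extreme measures are described by an analogue of the Edrei--Thoma theorem, in which the Plancherel parameter is replaced by an arbitrary finite measure on an interval. The two stochastic six-vertex models with the given weights are extreme; they correspond to the zero measure and to the Lebesgue measure. Equivalently, we find the minimal Martin boundary of the stochastic six-vertex particle system started from the step initial condition.
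\end{abstract}

\title{Gibbs measures of the six-vertex model in the quadrant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is the set of infinite-volume states of the six--vertex model near a domain wall corner.

A configuration of the model in the quadrant $\Z_{>0}\times\Z_{>0}$ is a set of \emph{occupied} edges forming up--right paths, which may touch at vertices but share no edges. One path enters each row from the left, and no paths enter from below. Let $\Omega$ be the set of all configurations. A vertex has weight $a$ if none or all of its edges are occupied, weight $b$ if a single path goes straight through it, and weight $c$ if a single path turns there. We assume $a,b,c>0$ and set $\Delta=\frac{a^2+b^2-c^2}{2ab}$.

A probability measure on $\Omega$ is \emph{Gibbs} if, given the configuration outside any finite set, the probability of each filling of this set is proportional to the product of its vertex weights. Six different weights give nothing new, since the Gibbs property depends only on $a=\sqrt{a_1a_2}$, $b=\sqrt{b_1b_2}$, $c=\sqrt{c_1c_2}$, see \cite[Lemma 2.1]{GN}.

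There is always the \emph{frozen} Gibbs measure, under which all paths are horizontal lines. Also, any Gibbs measure $M$ has \emph{shifts} $\Theta^{m,n}M$, $m,n\ge0$, obtained by attaching $m$ rows of horizontal $b$--vertices at the bottom and $n$ such columns on the left. The basic nontrivial example is the \emph{stochastic six--vertex model} $\P(b_1,b_2)$, $0<b_1,b_2<1$, of Gwa--Spohn \cite{GS} and Borodin--Corwin--Gorin \cite{BCG}. It is sampled vertex by vertex: a lone horizontal path goes straight with probability $b_1$, and a lone vertical path goes straight with probability $b_2$. (To match the pictures of \cite{BCG}, exchange occupied and empty edges.) Much is now known about this measure, see \cite{BCG}, \cite{A_limit}, \cite{ACH}. Its place among all Gibbs measures on $\Omega$ has remained unclear, and the lack of a classification was already pointed out in \cite[Section 2.1]{BCG}. We give such a classification for all weights.

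Our first result covers the disordered and antiferroelectric phases, and half of the ferroelectric one.

\begin{theorem}\label{Theorem_frozen}
If $a<b+c$, then the frozen measure is the only Gibbs measure on $\Omega$.
\end{theorem}

Limits of finite-volume measures are Gibbs. Thus for $a<b+c$ the corner of a large rectangle freezes, uniformly over all boundary conditions on its top and right sides. For the square with domain wall boundary conditions and $\Delta<1$, freezing follows from the work of Gorin and Liechty \cite{GL}.

When $a\ge b+c$, there are unique $0<p<1$ and $0<q\le1$ such that
\begin{equation}\label{eq_pq}
 b^2/a^2=qp^2,\qquad c^2/a^2=\chi(p),\qquad\text{where }\ \chi(z)=(1-z)(1-qz).
\end{equation}
Here $q=1$ exactly when $a=b+c$. For $x>0$ put
$$
 \delta(x)=\frac{(x-1)(x-q)}{x},\qquad
 \Pi_x(z)=\frac{1-(1+q-q/x)z}{1-xz}=1+\frac{\delta(x)\,z}{1-xz}.
$$
Let $\F$ be the set of functions
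\begin{equation}\label{eq_family}
 f(z)=\frac1{1-qz}\,\exp\left(\int_{[q,1]}\frac{z\,\nu(dx)}{1-xz}\right)\prod_{i=1}^\infty \Pi_{\alpha_i}(z)\,\Pi_{q/\beta_i}(z),
\end{equation}
where $\nu$ is a finite nonnegative Borel measure on $[q,1]$ and
$$
 \alpha_1\ge\alpha_2\ge\dots\ge1,\qquad \beta_1\ge\beta_2\ge\dots\ge1,\qquad \sum_i\bigl(\delta(\alpha_i)+\delta(\beta_i)\bigr)<\infty .
$$
Write $\nb_i\le\infty$ for the number of $b$--vertices in row $i$, and $\nr_i$ for the number of $c$--vertices in this row at which the path turns to the right. Note that $\nr_i<i$.

\begin{theorem}\label{Theorem_main}
Assume that $a\ge b+c$. For each $f\in\F$ with $\alpha_1<1/p$ there is a unique Gibbs measure $M_f$ such that
\begin{equation}\label{eq_Mf_intro}
 \EE\prod_{i=1}^k\left(\frac{z_i}{p}\right)^{\nb_i}\left(\frac{\chi(z_i)}{\chi(p)}\right)^{\nr_i}=\prod_{i=1}^k\frac{f(z_i)}{f(p)},\qquad k\ge1,\quad 0<z_i<p.
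\end{equation}
The extreme Gibbs measures on $\Omega$ are precisely the frozen measure and the measures $\Theta^{m,n}M_f$. Different data $(m,n,\alpha,\beta,\nu)$ give different measures.
\end{theorem}

\noindent{\bf Remark.} Every Gibbs measure is a unique mixture of extreme ones, so the theorem describes all of them. Take $\alpha_i\equiv\beta_i\equiv1$. The Lebesgue measure $\nu$ gives $f=(1-z)^{-1}$ and $M_f=\P(p,qp)$, which for $q<1$ is the model with a rarefaction fan studied in \cite{BCG}. The choice $\nu=0$ gives $\P(qp,p)$, which is the corner limit of the domain wall square found in \cite{GL}. In particular, every $\P(b_1,b_2)$ has a trivial tail $\sigma$--algebra.

\medskip

Formula \eqref{eq_family} should be compared with the functions $e^{\gamma z}\prod_i\frac{1+\beta_iz}{1-\alpha_iz}$ of Edrei and Thoma \cite{ASW}, \cite{E}, \cite{T}. These classify totally positive sequences, characters of the infinite symmetric group and, in a two-sided version \cite{V}, Gibbs measures on Gelfand--Tsetlin patterns. The same parameters govern the Macdonald deformation, by Matveev's proof \cite{M} of Kerov's conjecture. For the six--vertex model a single number $\gamma$ suffices only when $\Delta=1$. As soon as $\Delta>1$, it turns into an arbitrary measure.

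The closest earlier work that we know is by Gorin and Korotkikh \cite{GK}. They study the same question for the five--vertex model, the degeneration $q=0$ in which determinantal formulas are available. They construct a family of Gibbs measures and prove extremality for a subfamily, leaving completeness open. A related positivity problem for dual Grothendieck polynomials was posed by Yeliussizov \cite{Y}. For $\Delta>1$, measures built from Cauchy identities were analyzed in \cite{D}, \cite{DR}, and translation invariant states in the whole plane were studied in \cite{A_pure}.

Theorem \ref{Theorem_main} is also a statement about an interacting particle system. The rows of $\P(p,qp)$ form a Markov chain, which is a discrete time version of ASEP with step initial condition. Its Doob transforms are exactly the Gibbs measures in which no path runs along a row forever, see \eqref{eq_coherent}. Hence the measures $\Theta^{0,n}M_f$ form the minimal space--time Martin boundary of this chain. We expect, but do not prove, that the support of $\nu$ records which densities of the rarefaction fan are present in the limit shape of $M_f$.

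\medskip

The proof uses no determinantal or contour integral formulas, and it has two main parts. The first shows that an extreme measure is a joint eigenvector of all the commuting transfer matrices. The classical tool here is the ring theorem of Vershik and Kerov \cite{VK}, which needs a positivity that our transfer matrices lack. Instead, we use the Yang--Baxter equation to insert infinitely many new rows into a given Gibbs measure, and then average over these rows with logarithmic weights, in the spirit of Mermin and Wagner \cite{MW}.

The second part finds all positive eigenvectors. The parameters $\alpha_i,\beta_i$ are split off by removing poles, an idea from \cite{ASW} and \cite{M}. A higher spin line turns the remaining eigenvector into an almost monotone function of the height. The limit shape theorem of \cite{BCG} then shows that the logarithm of its eigenvalue defines a positive linear functional, and this functional is $\nu$.

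\section{Transfer matrices}\label{Section_transfer}

\subsection{Inhomogeneous weights}

If $\Delta\ge1$, define $q\in(0,1]$ by $1+q=2\Delta\sqrt q$. If $\Delta<1$, put $q=1$. In both cases set
$$
 \chi(z,w)=1-2\Delta\sqrt q\,w+qzw,\qquad \chi(z)=\chi(z,z),\qquad p=\frac b{a\sqrt q}.
$$
This agrees with \eqref{eq_pq} when $a\ge b+c$. We attach parameters to rows and columns. A vertex in a row with parameter $z$ and a column with parameter $w$ gets the $(a,b,c)$--weights
\begin{equation}\label{eq_weights}
 \left(1,\ \frac{\sqrt q\,(z-w)}{\chi(z,w)},\ \frac{\sqrt{\chi(z)\chi(w)}}{\chi(z,w)}\right).
\end{equation}
Columns have parameter $0$ unless we say otherwise. The original model has $z=p$.

With $\Delta=\cos\eta$, $\sqrt qz=\frac{\sin t}{\sin(t+\eta)}$ and $\sqrt qw=\frac{\sin s}{\sin(s+\eta)}$, the weights \eqref{eq_weights} become Baxter's weights $\sin(t-s+\eta):\sin(t-s):\sin\eta$; the cases $\Delta=\pm1$ are limits. The Yang--Baxter equation \cite[Chapter 9]{Bax} therefore gives the following standard fact.

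\smallskip
\noindent{\bf (YB)} \emph{The partition function of a rectangle with fixed boundary conditions is symmetric in the parameters of any two adjacent rows that have the same boundary conditions. The same holds for columns.}
\smallskip

Call a row \emph{complete} if only finitely many of its horizontal edges are occupied. If the rows $1,\dots,k$ are complete, then $k$ paths leave row $k$, in columns $x_1<\dots<x_k$. We encode them by the partition $\lambda^k=(x_k-k,\dots,x_1-1)$, whose length satisfies $\ell(\lambda^k)\le k$.

Given partitions $\mu,\lambda$ and $k\ge\ell(\mu)$, there is at most one complete row that leads from $\lambda^k=\mu$ to $\lambda^{k+1}=\lambda$. If it has $\nb^h$ horizontal $b$--vertices, $\nb^v$ vertical $b$--vertices and $\nr$ right turns, set
$$
 B_z(\mu,\lambda)=z^{\nb^h}(qz)^{\nb^v}\chi(z)^{\nr}.
$$
If there is no such row, set $B_z(\mu,\lambda)=0$. The result does not depend on $k$. We have $\nb^h-\nb^v=|\lambda|-|\mu|$, so the weight of the row is $\sqrt{\chi(z)}\,q^{(|\lambda|-|\mu|)/2}B_z(\mu,\lambda)$. By (YB), the matrices $B_z$ commute, and
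$$
 F_\lambda(z_1,\dots,z_k)=(B_{z_1}\cdots B_{z_k})(\varnothing,\lambda)
$$
is a symmetric polynomial. Up to normalization, it is a spin $1/2$ case of the functions of \cite{B}.

\subsection{Eigenvectors}

The matrix $B_0$ is the identity, so $F_\lambda(z_1,\dots,z_k,0)=F_\lambda(z_1,\dots,z_k)$. Rows with $\nb^v=0$ correspond to horizontal strips $\lambda/\mu$, so the lowest degree term of $F_\lambda$ is the Schur polynomial $s_\lambda$. Hence every symmetric power series in $k$ variables expands uniquely in the $F_\lambda$ with $\ell(\lambda)\le k$.

\begin{definition}
For a real formal series $f=1+f_1z+\cdots$, define the function $h^f$ on partitions by
\begin{equation}\label{eq_Cauchy}
 f(z_1)\cdots f(z_k)=\sum_\lambda F_\lambda(z_1,\dots,z_k)\,h^f(\lambda),\qquad k\ge1.
\end{equation}
We call $f$ \emph{positive} if $h^f\ge0$.
\end{definition}

Positivity depends on the weights only through $\Delta$. Each $h^f(\lambda)$ is a polynomial in the coefficients of $f$, so positivity is preserved by coefficientwise limits. On one-row partitions $h^f(L)=f_L$. Comparing \eqref{eq_Cauchy} for $k$ and $k+1$, we see that $h=h^f$ is the unique solution of
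\begin{equation}\label{eq_eigen}
 B_zh=f(z)h,\qquad h(\varnothing)=1,
\end{equation}
in the sense of formal series in $z$. Let $\cor(\mu)$ be the number of removable boxes of $\mu$. The coefficient of $z$ in \eqref{eq_eigen} reads
\begin{equation}\label{eq_first_order}
 \sum_{\lambda=\mu+\square}h(\lambda)+q\sum_{\lambda=\mu-\square}h(\lambda)=\bigl(f_1+2\Delta\sqrt q\,\cor(\mu)\bigr)h(\mu).
\end{equation}
We write $(L,\mu)$ for the partition $(L,\mu_1,\mu_2,\dots)$, where $L\ge\mu_1$.

\begin{lemma}\label{Lemma_Harnack}
Let $f$ be positive and $h=h^f$. Then $h>0$, the radius of convergence of $f$ lies in $(0,\infty)$, and $h(L,\mu)\le C_\mu h(L)$. If $z>0$ and $f(z)<\infty$, then \eqref{eq_eigen} holds at $z$, with absolutely convergent sums.
\end{lemma}
\begin{proof}
By \eqref{eq_first_order}, if $\lambda$ and $\mu$ differ by one box, then $h(\lambda)\le Ch(\mu)$, where $C$ depends only on $f$ and $\cor(\mu)$. This gives the first three claims. For fixed $\mu$, the entry $B_z(\mu,(L,\kappa))$ vanishes unless the partition $\kappa$ lies in a finite set, and for large $L$ it is multiplied by $z$ when $L$ increases by one. So $(B_uh)(\mu)$ converges absolutely and uniformly in the disc $|u|\le z$, and the formal identity becomes a numerical one.
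\end{proof}

If $f$ is positive and $f(p)<\infty$, we define $M_f$ as the law of the configuration whose rows $\varnothing=\lambda^0,\lambda^1,\dots$ form the Markov chain with transition probabilities
\begin{equation}\label{eq_Mf}
 B_p(\mu,\lambda)\,\frac{h^f(\lambda)}{f(p)\,h^f(\mu)}.
\end{equation}

\subsection{The case $\Delta\ge1$ as an interacting particle system}\label{Section_particles}

Let $\Delta\ge1$, so that $\chi(z)=(1-z)(1-qz)$. Put $T_z=(1-z)B_z$. For $0<z<1$ this is the transition matrix of $\P(z,qz)$. Likewise, $(1-qz)q^{|\lambda|-|\mu|}B_z(\mu,\lambda)$ is the transition matrix of $\P(qz,z)$. Therefore
\begin{equation}\label{eq_two_examples}
 h^{1/(1-z)}(\lambda)=1,\qquad h^{1/(1-qz)}(\lambda)=q^{|\lambda|}.
\end{equation}

Identify $\mu$ with the configuration of particles $\{\mu_j-j+1\}_{j\ge1}\subset\Z$. Reading a row from left to right, we see that $T_z$ visits the bonds $(i,i+1)$ in increasing order. At each bond a particle jumps to the right with probability $z$, or to the left with probability $qz$, if the target site is empty. The current content of site $i$ is the horizontal edge entering the vertex, and the content of site $i+1$ is the vertical one. The two jumps add and remove a box on the diagonal $i$, where the diagonal of a box is its column minus its row. Thus
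$$
 T_z=\cdots(1+zL_{-1})(1+zL_0)(1+zL_1)\cdots,
$$
where $L_i$ is the generator that performs these two jumps at rates $1$ and $q$.

\begin{lemma}\label{Lemma_transpose}
Let $\Psi(z)=(1-z)f(z)$ and $\bar z=\frac{-z}{1-(1+q)z}$. Define $f^*$ by $(1-z)f^*(z)=1/\Psi(\bar z)$. Then $h^{f^*}(\lambda)=h^f(\lambda')$, where $\lambda'$ is the transposed partition.
\end{lemma}
\begin{proof}
Since $L_i^2=-(1+q)L_i$, we have $(1+zL_i)(1+\bar zL_i)=1$. Transposition exchanges $L_i$ and $L_{-i}$. It therefore reverses the order of the factors and turns $T_z$ into $T_{\bar z}^{-1}$. (For a fixed initial partition and a fixed power of $z$, only finitely many factors matter.) Now use \eqref{eq_eigen}.
\end{proof}

Multiplying $f$ by $\frac{1-x_1z}{1-x_2z}$ multiplies $f^*$ by $\frac{1-(1+q-x_2)z}{1-(1+q-x_1)z}$. In particular,
\begin{equation}\label{eq_star}
 (f\,\Pi_x)^*=f^*\,\Pi_{q/x},\qquad \left(f\cdot\frac{1-qz}{1-z}\right)^*=f^*\cdot\frac{1-qz}{1-z}.
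\end{equation}

\section{Extreme Gibbs measures}\label{Section_extreme}

In this section $a,b,c>0$ are arbitrary. Reflect a configuration in the diagonal and exchange occupied and empty edges. This involution preserves $\Omega$ and the weights. We call a column \emph{complete} if it is mapped to a complete row, that is, if only finitely many of its vertical edges are empty. A measure is \emph{complete} if almost surely all rows and columns are complete. Our goal is the following statement.

\begin{theorem}\label{Theorem_extreme}
The extreme Gibbs measures are the frozen measure and the measures $\Theta^{m,n}M_f$, where $f$ is positive and $f(p)<\infty$. Each such $M_f$ is complete.
\end{theorem}

We also need \emph{$\y$--Gibbs} measures, defined in the same way with parameter $y_i$ in row $i$, where $y_i>0$ and $\chi(y_i)>0$. We use two general facts \cite[Chapter 7]{Ge}. A $\y$--Gibbs measure is extreme if and only if it is tail trivial, and every $\y$--Gibbs measure is a unique mixture of extreme ones.

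\subsection{Escaping paths}

\begin{lemma}\label{Lemma_escape}
Suppose that $y_1\ge y_i$ for all $i$. Under a $\y$--Gibbs measure, almost surely, if the first row is complete, then all rows are.
\end{lemma}
\begin{proof}
Suppose not. Then for some $k\ge1$ there is a configuration $\omega_0$ of the first $k+1$ rows that has positive probability, and in which row $k+1$ is the only incomplete one. Let $X$ be the set of the $k$ columns in which paths leave row $k+1$ upwards.

For $x>\max X$ define $\omega_x$ as follows. The first path runs along row $1$ to column $x$, goes up to row $k+1$, and follows that row forever. The other $k$ paths form a fixed arrangement in rows $2,\dots,k+1$ that ends at $X$. Each $\omega_x$ differs from $\omega_0$ at finitely many vertices. By the Gibbs property, $\PP(\omega_x)>0$ and $\PP(\omega_{x+1})/\PP(\omega_x)=y_1/y_{k+1}\ge1$. This is impossible for infinitely many disjoint events.
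\end{proof}

\begin{corollary}\label{Corollary_shift}
An extreme Gibbs measure is either frozen or of the form $\Theta^{m,n}M$, with $M$ extreme and complete.
\end{corollary}
\begin{proof}
Completeness of a given row is a tail event. An incomplete first row consists of horizontal $b$--vertices. Conditioning on this event and deleting the row gives a Gibbs measure again. So by Lemma \ref{Lemma_escape} and induction, the incomplete rows are the first $m$ rows for some $m\le\infty$, and they consist of horizontal $b$--vertices. By the involution, the same holds for columns, with some $n\le\infty$. For an extreme measure $m$ and $n$ are constant. If one of them is infinite, the measure is frozen. Otherwise delete these rows and columns.
\end{proof}

\subsection{Generating functions}

Consider a $\y$--Gibbs measure with complete rows. Given $\lambda^k$, the first $k$ rows have finitely many fillings, which agree outside a finite set. Hence
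\begin{equation}\label{eq_coherent}
 \PP(\lambda^1,\dots,\lambda^k)=h_k(\lambda^k)\prod_{i=1}^kB_{y_i}(\lambda^{i-1},\lambda^i),\qquad h_0=1,\quad h_{k-1}=B_{y_k}h_k,
\end{equation}
for some nonnegative functions $h_k$ on partitions of length at most $k$. Conversely, any such sequence $(h_k)$ defines a $\y$--Gibbs measure with complete rows. Set
$$
 \xi_i(z)=\frac{B_z(\lambda^{i-1},\lambda^i)}{B_{y_i}(\lambda^{i-1},\lambda^i)}=\left(\frac z{y_i}\right)^{\nb_i}\left(\frac{\chi(z)}{\chi(y_i)}\right)^{\nr_i}.
$$
Then $\xi_i(y_i)=1$, the variable $\xi_i(z)$ is bounded uniformly in $|z|\le y_i$, and
\begin{equation}\label{eq_exchange}
 \EE\left[\xi_1(z_1)\cdots\xi_N(z_N)\,\middle|\,\lambda^N\right]=\frac{F_{\lambda^N}(z_1,\dots,z_N)}{F_{\lambda^N}(y_1,\dots,y_N)}.
\end{equation}

When $y_i\equiv p$, we put
$$
 G(z_1,\dots,z_k)=\EE\,\xi_1(z_1)\cdots\xi_k(z_k)=\sum_\lambda F_\lambda(z_1,\dots,z_k)\,h_k(\lambda).
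$$
The series converges uniformly for $|z_i|\le p$. So the Taylor expansion of $G$ at $0$ determines the $h_k$, and hence the measure. The measure $M_f$ is the Gibbs measure with $h_k=h^f/f(p)^k$, and for it $G=\prod_i f(z_i)/f(p)$.

\subsection{Inserting rows}

Fix $w\in(0,p)$ such that $\chi>0$ on $[w,p]$, and let $\y=(p,w,p,w,\dots)$. Let $Q$ be a $\y$--Gibbs measure with complete rows, given by functions $h'_k$. Since the matrices $B_z$ commute, the functions $h_k=B_w^kh'_{2k}$ satisfy \eqref{eq_coherent} with all parameters equal to $p$. They define a Gibbs measure $\pi Q$. It depends linearly on $Q$, and its generating function is
\begin{equation}\label{eq_projection}
 G(z_1,\dots,z_k)=\EE_Q\,\xi_1(z_1)\,\xi_3(z_2)\cdots\xi_{2k-1}(z_k).
\end{equation}

\begin{proposition}\label{Proposition_insertion}
Every extreme complete Gibbs measure $M$ equals $\pi Q$ for some extreme $\y$--Gibbs measure $Q$ with complete rows.
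\end{proposition}
\begin{proof}
It suffices to find any $Q$ with complete rows and $\pi Q=M$. Indeed, $M$ is extreme, so almost every extreme component of $Q$ is then also mapped to $M$. Let $G$ be the generating function of $M$.

Fix $n$. The columns of $M$ are complete, so there is $N\ge n$ for which the event $E_n=\{\ell(\lambda^N)\le N-n\}$ has probability greater than $1-1/n$. Consider a lattice with $N+n$ rows. The first $2n$ rows have parameters $p,w,\dots,p,w$, and the others have parameter $p$. The columns $n+1,\dots,2n$ have parameter $w$, and the others have parameter $0$. All weights \eqref{eq_weights} are then nonnegative. We require the $N+n$ paths to exit at the top according to a partition $\lambda$ with $\ell(\lambda)\le N-n$. In particular, the first $2n$ columns are occupied at the top.

Replace the $N$ parameters $p$ by $z_1,\dots,z_N\in[w,p]$, and compute the partition function. By (YB) we may move the $w$--rows to the bottom and the $w$--columns to the far left. The corner vertex now has weights $(1,0,1)$. So the first path turns there, and the rest of the first row and column consists of $a$--vertices, as in Korepin's recursion \cite{Ko}. After removing $n$ such hooks we are left with $N$ rows and homogeneous columns. The partition function is therefore
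\begin{equation}\label{eq_cancel}
 q^{|\lambda|/2}\,F_\lambda(z_1,\dots,z_N)\prod_{i=1}^N\sqrt{\chi(z_i)}.
\end{equation}

Sample $\lambda$ as $\lambda^N$ under $M(\,\cdot\mid E_n)$. Then sample the configuration of the new lattice with all $z_i=p$, and extend it to the quadrant in any way. Call its law $Q_n$. Pass to a subsequence along which $Q_n$ converges weakly to some $Q$ on the compact space $\Omega$. The $w$--columns move off to infinity, so $Q$ is $\y$--Gibbs.

For odd $i<2n$ and $z\in(w,p)$, let $\hat\xi_i(z)$ be $\sqrt{\chi(p)/\chi(z)}$ times the factor by which the weight of row $i$ changes when its parameter is changed to $z$. By \eqref{eq_cancel} and \eqref{eq_exchange},
\begin{equation}\label{eq_Qn}
 \EE_{Q_n}\prod_{j=1}^k\hat\xi_{2j-1}(z_j)=\EE_M\Bigl[\,\prod_{j=1}^k\xi_j(z_j)\Bigm|E_n\Bigr]\xrightarrow[n\to\infty]{}G(z_1,\dots,z_k).
\end{equation}
The $b$--weight in \eqref{eq_weights} increases with $z$, and row $i$ has fewer than $2i$ vertices of type $c$. Hence $0\le\hat\xi_i(z)\le C_i$, uniformly in $n$.

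Let $x\le\infty$ be the column in which the first path turns. Then $\hat\xi_1(z)=(z/p)^{x-1}$ if $x\le n$, and $\hat\xi_1(z)\le C(z/p)^n$ otherwise. So \eqref{eq_Qn} gives $\EE_Q(z/p)^{x-1}=G(z)$. Letting $z\uparrow p$, we get $Q(x<\infty)=1$. By Lemma \ref{Lemma_escape}, all rows are complete under $Q$.

Finally, consider the event that $2k$ paths leave row $2k$ within the first $L$ columns. It depends on finitely many edges, and its $Q$--probability tends to $1$ as $L\to\infty$. On this event, for $n\ge L$, the variables $\hat\xi_{2j-1}$, $j\le k$, coincide with $\xi_{2j-1}$ and depend on finitely many edges. They are also bounded, so \eqref{eq_Qn} yields \eqref{eq_projection} for $z_j\in(w,p)$. By analyticity, $\pi Q=M$.
\end{proof}

\subsection{Multiplicativity}

\begin{lemma}\label{Lemma_MW}
Consider a tail trivial $\y$--Gibbs measure with complete rows, where $\y$ is now any sequence with $y_i=w$ for all even $i$. Suppose that $\EE\,\xi_2(z)<\infty$ for $z$ near $w$. Let $Y$ be a finite product of variables $\xi_j(z_j)$ over distinct odd $j$, with $0<z_j\le y_j$. Then
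$$
 \EE\bigl[Y\xi_2'(w)\bigr]=\EE[Y]\;\EE\bigl[\xi_2'(w)\bigr].
$$
\end{lemma}
\begin{proof}
All indices $i,j$ in this proof are even. Put
$$
 S_i=\xi_i'(w)=\nb_i/w+\nr_i\,(\ln\chi)'(w).
$$
By \eqref{eq_exchange} and the symmetry of $F_\lambda$, the function $\gamma(z)=\EE\,\xi_i(z)$ does not depend on $i$. Since $\nr_i<i$, each $\nb_i$ has an exponential moment, and we may differentiate:
$$
 \EE S_i=\gamma'(w),\qquad \EE\bigl[S_i^2-\nb_i/w^2+\nr_i\,(\ln\chi)''(w)\bigr]=\gamma''(w).
$$
The first identity gives $\EE\,\nb_i=O(i)$. The second then gives $\EE S_i^2=O(i)$. Differentiating \eqref{eq_exchange} and using symmetry again, we see that $\EE[YS_i]$ does not depend on $i$, and that $\EE[S_iS_j]$ takes the same value $K$ for all $i\ne j$.

Let $A_n=\sum_i t_{n,i}S_i$, where the weights $t_{n,i}$ are supported on even $i\in(n,n^2]$, are proportional to $1/i$, and sum to $1$. Then $\sum_i i\,t_{n,i}^2=O(1/\ln n)$. By the Cauchy--Schwarz inequality,
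$$
 \EE[A_nA_{n'}]=K+\sum_it_{n,i}\,t_{n',i}\,(\EE S_i^2-K)\xrightarrow[n,n'\to\infty]{}K.
$$
So $A_n$ converges in $L^2$. Since $A_n$ depends only on the rows above $n$, the limit is tail measurable, and hence equals the constant $\EE S_2$. Thus $\EE[YS_2]=\EE[YA_n]\to\EE[Y]\,\EE[S_2]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem_extreme}]
Let $M$ be extreme and complete, with generating function $G$. Take $w$ and $Q$ as in Proposition \ref{Proposition_insertion}. The measure $Q'=\xi_1(w)\,Q/G(w)$ is Gibbs for the parameters $(w,w,p,w,p,\dots)$. It is absolutely continuous with respect to $Q$, hence tail trivial.

Let $\z=(z_1,\dots,z_k)\in(0,p]^k$ and $Y=\prod_{j=1}^k\xi_{2j+1}(z_j)$. Exchanging the first two variables in \eqref{eq_exchange} and using \eqref{eq_projection}, we get for $z$ near $w$
$$
 \EE_{Q'}\bigl[\xi_2(z)\bigr]=\frac{G(z)}{G(w)}<\infty,\qquad \EE_{Q'}\bigl[Y\xi_2(z)\bigr]=\frac{G(z,\z)}{G(w)}.
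$$
Lemma \ref{Lemma_MW} now says that the derivative of $G(z,\z)/G(z)$ vanishes at $z=w$. This holds for every $w<p$ close to $p$. By analyticity the ratio does not depend on $z$, and setting $z=p$ gives $G(z,\z)=G(z)G(\z)$. Hence $G(z_1,\dots,z_k)=\prod_iG(z_i)$.

The number $G(0)$ is the probability that the first path turns in column $1$. It is positive, because column $1$ is complete, and any $\lambda^N$ with $\ell(\lambda^N)<N$ admits a filling with such a turn. Put $f=G/G(0)$. By \eqref{eq_Cauchy}, $h_k=G(0)^kh^f$ on partitions of length at most $k$. So $f$ is positive, $f(p)=1/G(0)<\infty$, and $M=M_f$. Together with Corollary \ref{Corollary_shift}, this shows that every extreme measure is on our list.

Conversely, let $f$ be positive with $f(p)<\infty$, and decompose $M_f$ into extreme measures. The components have complete rows, so they have the form $\Theta^{0,n}M_g$ with $M_g$ complete. The generating function of such a component is $\prod_i\hat g(z_i)$, where $\hat g(z)=(z/p)^ng(z)/g(p)$. Taking $k=1$ and $k=2$, we find that the random number $\hat g(z)$ has mean $f(z)/f(p)$ and variance $0$, for each $z\in(0,p)$. So almost surely $n=0$ and $g=f$. Thus $M_f$ is extreme and complete, and its shifts are tail trivial as well.
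\end{proof}

\section{Positive eigenvectors}\label{Section_positive}

In this section and the next one, $\Delta\ge1$. Together they prove the following analogue of the Edrei--Thoma theorem.

\begin{theorem}\label{Theorem_positive}
A series $f$ is positive if and only if $f\in\F$.
\end{theorem}

We will use the functions $\phi_z(x)=\frac z{1-xz}$ and the identity
\begin{equation}\label{eq_log}
 \ln\frac{1-x_1z}{1-x_2z}=\int_{x_1}^{x_2}\phi_z(x)\,dx .
\end{equation}

\subsection{Adding a factor}

Write $[g]=1+q+\dots+q^{g-1}$. For $\mu\subset\lambda$, let $g_i$ be the number of boxes of $\lambda/\mu$ on the diagonal $i$. Equivalently, $g_i$ is the excess of particles of $\lambda$ over particles of $\mu$ strictly to the right of site $i$. Define $D(\lambda,\mu)$ as the product over $i\in\Z$ of the factors
\begin{equation}\label{eq_D}
\begin{cases}
 1-(1-x_2)[g_i],& i\text{ is empty in both }\lambda\text{ and }\mu,\\
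 1-(x_1-q)[g_i],& i\text{ is occupied in both},\\
 [g_i+1]\bigl(x_2-x_1+(1-x_2)(x_1-q)[g_i]\bigr),& i\text{ is occupied in }\lambda\text{ only},\\
 1,& i\text{ is occupied in }\mu\text{ only}.
\end{cases}
\end{equation}

\begin{lemma}\label{Lemma_D}
If $\tilde f=f\cdot\frac{1-x_1z}{1-x_2z}$, then $h^{\tilde f}(\lambda)=\sum_{\mu\subset\lambda}D(\lambda,\mu)\,h^f(\mu)$.
\end{lemma}
\begin{proof}
By \eqref{eq_Cauchy}, it is enough to prove that
\begin{equation}\label{eq_Pieri}
 F_\mu(z_1,\dots,z_k)\prod_{i=1}^k\frac{1-x_1z_i}{1-x_2z_i}=\sum_{\lambda\supset\mu}F_\lambda(z_1,\dots,z_k)\,D(\lambda,\mu).
\end{equation}
The coefficients of both sides are polynomials in $q,x_1,x_2$. So we may assume that $q<1$ and that $x_1=\frac{\sigma+q\theta}{\sigma+\theta}$, $x_2=\frac{1+q\theta}{1+\theta}$ with generic $\sigma,\theta$.

Introduce an auxiliary line that can carry any number $g\ge0$ of paths. When it crosses an ordinary line with parameter $z$, the state of the latter changes from $e$ to $e'$, and $g$ becomes $g+e-e'$. The weights for $e\to e'$ are
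$$
\begin{array}{ll}
 0\to0:\ \ (1-z)+\theta q^g(1-qz),\qquad& 0\to1:\ \ \theta(1-q^g)(1-qz),\\[2pt]
 1\to1:\ \ \theta(1-qz)+\sigma q^g(1-z),& 1\to0:\ \ (1-\sigma q^g)(1-z),
\end{array}
$$
all divided by $(1-z)+\theta(1-qz)$. These are the stochastic higher spin weights of \cite{BP}, with $s^2=\sigma$ and $-su=\theta\frac{1-qz}{1-z}$. They satisfy the Yang--Baxter equation \cite{B}, \cite{BP} in the following form, which can also be checked directly. Let a row with parameter $z$ meet a column with parameter $0$ at a vertex with the weights of $\P(z,qz)$. The auxiliary line may cross the column and then the row before they meet, or it may cross the row and then the column after they meet. For given incoming and outgoing states of the three lines, the two total weights are equal.

Take a rectangle with $k$ rows and $K$ columns and our usual inputs. The auxiliary line runs from its bottom right corner to its top left corner, and is empty at both ends. We require the rows to end empty and the columns to end in the state $\mu$. Put $\varkappa=\frac{\theta+\sigma}{1+\theta}$.

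Suppose the line passes along the bottom side and then along the left side. On the bottom it meets only empty edges. On the left $g$ cannot decrease, so it stays equal to $0$. The partition function is $\varkappa^k\prod_i(1-z_i)$ times the left side of \eqref{eq_Pieri}.

Now let the line pass along the right side and then along the top. Configurations in which a path leaves the rectangle through the right side have order at least $K-k$ in the $z_i$. In the other configurations the paths leave through the top in some state $\lambda$, and the auxiliary line changes $\lambda$ to $\mu$. Pair each step $g\to g+1$ with a step $g+1\to g$, and use $1-x_2=\frac{\theta(1-q)}{1+\theta}$ and $x_1-q=\frac{\sigma(1-q)}{\sigma+\theta}$. The weight of the line becomes $\varkappa^kD(\lambda,\mu)$. Letting $K\to\infty$ gives \eqref{eq_Pieri}.
\end{proof}

\begin{corollary}\label{Corollary_sufficient}
Every $f\in\F$ is positive.
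\end{corollary}
\begin{proof}
If $q\le x_1\le x_2\le1$, then all factors in \eqref{eq_D} are nonnegative. For the factor $\Pi_x$ we have $x_2=x$ and $x_1=x-\delta(x)$. The third line of \eqref{eq_D} then vanishes at $g_i=1$, so only $g_i\le1$ can occur. The remaining factors are $1$, $x$, $q/x$ and $\delta(x)$, which are nonnegative for $x\in(0,q]\cup[1,\infty)$.

Start from $1/(1-qz)$, which is positive by \eqref{eq_two_examples}, multiply by finitely many such factors, and pass to the limit using \eqref{eq_log}. If $q<1$, any $\nu$ is a weak limit of finite sums of Lebesgue measures on subintervals of $[q,1]$. If $q=1$, then $e^{\gamma z/(1-z)}$ is the limit of $(\Pi_\alpha)^n$ as $n\to\infty$, with $\alpha\ge1$ and $n\delta(\alpha)=\gamma$.
\end{proof}

\subsection{Removing poles}

\begin{lemma}\label{Lemma_pole}
If $f$ is positive and has radius of convergence $1/\alpha$, then $f/\Pi_\alpha$ is positive.
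\end{lemma}
\begin{proof}
Let $h=h^f$. We do not know that $f(1/\alpha)=\infty$, so we use a device of Patterson \cite{P}. Choose $t_L>0$ with $t_{L+1}/t_L\to1$ and $\sum_Lt_L\alpha^{-L}h(L)=\infty$. To do this, keep the ratio equal to $1+1/j$ until the partial sum exceeds $j$, and then pass to $j+1$. By Lemma \ref{Lemma_Harnack}, along some sequence $r\uparrow1/\alpha$ the limits
$$
 h'(\mu)=\lim\frac{\sum_Lt_Lr^L\,h(L,\mu)}{\sum_Lt_Lr^L\,h(L)}\ge0
$$
exist for all $\mu$, and $h'(\varnothing)=1$. The denominator tends to infinity. So finitely many values of $L$ do not affect the limit, and replacing $h(L,\mu)$ by $h(L+m,\mu)$ multiplies it by $\alpha^m$.

Fix $\mu$ and work modulo a fixed power of $z$. For large $L$ the rightmost path of $(L,\mu)$ does not interact with the others. Therefore
$$
 f(z)\,h(L,\mu)=\sum_\lambda B_z(\mu,\lambda)\Bigl(qz\,h(L-1,\lambda)+\chi(z)\sum_{m\ge0}z^m\,h(L+m,\lambda)\Bigr).
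$$
Passing to the limit, we get
$$
 f(z)\,h'=\left(\frac{qz}\alpha+\frac{\chi(z)}{1-\alpha z}\right)B_zh'=\Pi_\alpha(z)\,B_zh'.
$$
By \eqref{eq_eigen}, $h'=h^{f/\Pi_\alpha}$.
\end{proof}

Call a positive series $g$ \emph{reduced} if both $g$ and $g^*$ converge in the open unit disc.

\begin{corollary}\label{Corollary_reduced}
Every positive $f$ equals $g\prod_i\Pi_{\alpha_i}\Pi_{q/\beta_i}$, with $g$ reduced and $\alpha_i,\beta_i$ as in \eqref{eq_family}.
\end{corollary}
\begin{proof}
Apply Lemma \ref{Lemma_pole} repeatedly, as long as the radius of convergence $1/\alpha_i$ is less than $1$. If the process stops, let the remaining $\alpha_i$ be $1$; note that $\Pi_1=\Pi_q=1$. The only pole of $1/\Pi_\alpha$ is at $1/(\alpha-\delta(\alpha))>1/\alpha$, so the $\alpha_i$ do not increase. Each step lowers the coefficient of $z$ by $\delta(\alpha_i)$, so $\sum_i\delta(\alpha_i)\le f_1$ and $\alpha_i\to1$. The limit $f^\circ=f/\prod_i\Pi_{\alpha_i}$ is positive. It is holomorphic in $|z|<1/\alpha_i$ for every $i$, hence in the unit disc.

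Now do the same with $(f^\circ)^*$, which is positive by Lemma \ref{Lemma_transpose}, and call the resulting parameters $\beta_i$. By \eqref{eq_star}, the series $g=f^\circ/\prod_i\Pi_{q/\beta_i}$ is positive, and $g^*$ converges in the unit disc. The denominator of $1/\Pi_{q/\beta}$ is $1-(1+q-\beta)z$, with $1+q-\beta\le1$. So $g$ continues analytically along $[0,1)$. Its coefficients are nonnegative, and by Pringsheim's theorem it converges in the unit disc.
\end{proof}

\subsection{The case $\Delta=1$}

\begin{proposition}\label{Proposition_critical}
If $q=1$ and $g$ is reduced, then $(1-z)g(z)=e^{\gamma z/(1-z)}$ for some $\gamma\ge0$.
\end{proposition}
\begin{proof}
Let $\Psi=(1-z)g$ and $Y(z)=z/(1-z)$, and write $\ln\Psi(z)=\psi(Y(z))$. Since $Y(\bar z)=-Y(z)$, the corresponding function for $g^*$ is $-\psi(-y)$. Both series are reduced, so $\psi$ extends to a real analytic function on $\R$.

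Take any $0<w<p<1$, and consider the measure $M_g$ for the weights $(1,p,1-p)$. It is complete by Theorem \ref{Theorem_extreme}, so its first column has exactly one $c$--vertex. Let $t$ be the row of this vertex. Give the first column the parameter $w$. By \eqref{eq_weights}, its weights become $(1,s,1-s)$, where $Y(s)=Y(p)-Y(w)$ and so $0<s<p$. This multiplies the weight of a configuration by
$$
 \zeta=\frac{1-s}{1-p}\left(\frac sp\right)^{t-1}.
$$
Giving row $i$ the parameter $w$ instead multiplies the weight by $\eta_i=\frac{1-w}{1-p}\,\xi_i(w)$. By \eqref{eq_Mf}, the conditional expectation of $\eta_i$ given the lower rows is $\Psi(w)/\Psi(p)$.

Let $\zeta_i$ be the factor obtained by making both changes, so that the vertex $(1,i)$ has weights $(1,0,1)$. Conditioning on $\lambda^N$ and using (YB), we see that $\EE[\zeta_i;t\le N]$ is the same for all $i\le N$. Hence $\EE\zeta_i$ does not depend on $i$. Moreover,
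$$
 \zeta_1=\frac{\mathbf 1_{t=1}}{1-p},\qquad \zeta_i=\zeta\,\eta_i\,\mathbf 1_{t<i}+\left(\frac sp\right)^{i-1}\frac{\eta_i}{1-w}\,\mathbf 1_{t=i},
$$
and $\PP(t=1)=1/g(p)$. Letting $i\to\infty$ gives $1/\Psi(p)=\EE\zeta\cdot\Psi(w)/\Psi(p)$. In other words,
$$
 \Phi(s):=\frac{e^{-\psi(Y(p)-Y(s))}}{1-s}=\frac1{1-p}\,\EE\left(\frac sp\right)^{t-1},\qquad 0<s<p.
$$

So $\Phi$ has nonnegative Taylor coefficients. It is analytic along $[0,1)$, so by Pringsheim's theorem its series converges there. Hence $\ln\Phi$ is a convex function of $\ln s$. In the variable $v=Y(s)$ we have $s\frac d{ds}=v(1+v)\frac d{dv}$, and convexity says that
$$
 1+(1+2v)\,\psi'(y)-v(1+v)\,\psi''(y)\ge0,\qquad y=Y(p)-v.
$$
As $p$ is arbitrary, we can fix $y\in\R$ and let $v\to\infty$. This gives $\psi''\le0$. The same argument for $g^*$ gives $\psi''\ge0$. Thus $\psi(y)=\gamma y$, and the last inequality gives $\gamma\ge0$.
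\end{proof}

\section{Asymptotics}\label{Section_asymptotics}

In this section $q<1$. Together with Corollaries \ref{Corollary_sufficient} and \ref{Corollary_reduced} and Proposition \ref{Proposition_critical}, the following statement proves Theorem \ref{Theorem_positive}.

\begin{theorem}\label{Theorem_Herglotz}
Let $g$ be reduced and put $\tilde\Psi(z)=(1-qz)g(z)$. There is a finite nonnegative measure $\nu$ on $[q,1]$ such that $\ln\tilde\Psi(z)=\int\phi_z\,d\nu$.
\end{theorem}

The theorem rests on a comparison of eigenvalues, proved in Section \ref{Section_comparison}.

\begin{proposition}\label{Proposition_comparison}
Let $\z=(z_l)$ and $\w=(w_l)$ be nonempty finite lists of numbers in $(0,1/2)$. If $\sum_l\phi_{z_l}>\sum_l\phi_{w_l}$ on $[q,1]$, then $\prod_l\tilde\Psi(z_l)\ge\prod_l\tilde\Psi(w_l)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Theorem_Herglotz}]
The functions $\phi_z$, $0<z<1/2$, are linearly independent on $[q,1]$. So $\Lambda(\phi_z)=\ln\tilde\Psi(z)$ defines a linear functional on their span. By Proposition \ref{Proposition_comparison}, $\Lambda$ is nonnegative on strictly positive combinations with integer coefficients; add a common element to both lists if one is empty. By scaling and continuity in the coefficients, $\Lambda$ is nonnegative on all nonnegative combinations. The span contains a strictly positive function, so by M.~Riesz's extension theorem $\Lambda$ extends to a positive functional on $C[q,1]$. This is the required measure, and the identity extends from $(0,1/2)$ by analyticity.
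\end{proof}

\subsection{Estimates for the height function}

Let $d_i(\lambda)$ be the number of boxes of $\lambda$ on the diagonal $i$. Then $H_i(\lambda)=d_i(\lambda)+i^+$ is the number of empty sites in $(-\infty,i]$, where $i^+=\max(i,0)$. For $\z=(z_1,\dots,z_m)\in(0,1/2)^m$, let $\PP^\z_n$ be the probability measure $(T_{z_1}\cdots T_{z_m})^n(\varnothing,\cdot)$ on partitions. For $0\le\rho\le1$ put
\begin{gather*}
 J_z(\rho)=(1-q)\,\rho(1-\rho)\,\phi_z\bigl(q+(1-q)\rho\bigr),\qquad J_\z=\sum_lJ_{z_l},\\
 \H_\z(v)=\max_{0\le\rho\le1}\bigl(\rho v+J_\z(\rho)\bigr).
\end{gather*}
We have $J_z(\rho)=\rho-\sigma_z(\rho)$, where
$$
 \sigma_z(\rho)=\frac{\kappa\rho}{1-(1-\kappa)\rho},\qquad\kappa=\frac{1-z}{1-qz}<1.
$$
The function $\sigma_z$ has positive derivative and is strictly convex, so $J_\z$ is strictly concave. Consequently $\H_\z(v)>v^+$ for $-v_-<v<v_+$, and $\H_\z(v)=v^+$ otherwise, where
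$$
 v_+=-J_\z'(1)=\sum_l\frac{(1-q)z_l}{1-z_l},\qquad v_-=J_\z'(0)=\sum_l\frac{(1-q)z_l}{1-qz_l}.
$$

Let $H(x,y)$ be the number of empty edges among the first $x$ vertical edges that leave row $y$. Thus $H(x,0)=x$, $H(0,y)=0$, and $H(x,N)=H_{x-N}(\lambda^N)$. Theorem 1.1 of \cite{BCG} states that under $\P(z,qz)$, for $x,y>0$, the ratio $H(\lfloor Lx\rfloor,\lfloor Ly\rfloor)/L$ converges in probability as $L\to\infty$. The limit is $(\sqrt x-\sqrt{\kappa y})^2/(1-\kappa)$ if $\kappa<x/y<1/\kappa$, and $(x-y)^+$ otherwise. This equals $\max_\rho(\rho x-\sigma_z(\rho)y)$. Hence
\begin{equation}\label{eq_BCG}
 \lim_{L\to\infty}L^{-1}\,\EE\,H\bigl(\lfloor(1+v)L\rfloor,L\bigr)=\H_z(v),\qquad v>-1.
\end{equation}

\begin{lemma}\label{Lemma_bulk}
For every $\eps>0$ there is $c>0$ such that, as $n\to\infty$,
\begin{gather*}
 \PP_n^\z\bigl(\exists i:\ H_i(\lambda)<n\H_\z(i/n)-\eps n\bigr)\to0,\\
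 \PP_n^\z\bigl(\exists i:\ H_i(\lambda)>n\H_\z(i/n)+\eps n\bigr)=O\bigl(e^{-cn^2}\bigr).
\end{gather*}
\end{lemma}
\begin{proof}
Both $H_i$ and $i-H_i$ are nondecreasing in $i$, and $H_i\ge i^+$. So it suffices to treat a single $i=\lfloor vn\rfloor$ with $v\in[-v_-,v_+]$.

Attach independent variables $e_{x,y}$ to the vertices. In a row with parameter $z<1/2$, they equal $1,-1,0$ with probabilities $z$, $qz$, $1-z-qz$. Checking the four possible inputs of a vertex shows that the model can be sampled as follows: $H(x,y)$ is the point of the interval
$$
 \Bigl[\max\bigl(H(x-1,y),\,H(x,y-1)-1\bigr),\ \min\bigl(H(x-1,y)+1,\,H(x,y-1)\bigr)\Bigr]
$$
that is nearest to $H(x-1,y-1)+e_{x,y}$. This rule is monotone and commutes with adding constants. Among all boundary conditions with $H(0,0)=0$, ours has the largest values of $H$.

For the lower bound we compare with the stationary model of \cite{A_stat}. Let the incoming edges be independent. Those at the bottom are empty with probability $\rho$, and those on the left are empty with probability $\sigma=\sigma_z(\rho)$, where $z$ is the parameter of the row. Since $(1-\sigma)\rho(1-z)=\sigma(1-\rho)(1-qz)$, the two outputs of a vertex have the same product law as its two inputs. So the vertical edges leaving each row are again independent and empty with probability $\rho$. By the law of large numbers, the height of this model at $(mn+i,mn)$ is $n(\rho v+J_\z(\rho))+o(n)$ in probability. Choosing the best $\rho$ gives the first claim.

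For the upper bound we combine subadditivity, as in \cite{DL}, with Kesten's argument for upper tails in first passage percolation \cite{Ke}. For a rectangle $\mathcal R$, run the above rule inside $\mathcal R$, with our boundary values translated to its bottom left corner. Let $H_{\mathcal R}$ be the resulting value at its top right corner. By monotonicity, the increment of $H$ between these two corners is at most $H_{\mathcal R}$.

Choose $\rho$ with $v=-J'_\z(\rho)$, and put $v_l=-J'_{z_l}(\rho)>-1$. Then $\sum_lv_l=v$ and $\sum_l\H_{z_l}(v_l)=\H_\z(v)$. Fix a large $L\ge m/\eps$, and let $K=\sum_l\lfloor(1+v_l)L\rfloor$ and $n'=\lfloor n/L\rfloor$. The matrices $T_z$ commute, so we may arrange the first $n'mL$ rows in $n'$ periods, each made of $L$ rows with parameter $z_1$, then $L$ rows with parameter $z_2$, and so on.

A block of width $K$ in one period contains a diagonal chain of $m$ homogeneous rectangles of sizes $\lfloor(1+v_l)L\rfloor\times L$. Let $X\in[0,K]$ be the sum of their variables $H_{\mathcal R}$. By \eqref{eq_BCG}, $\EE X\le L(\H_\z(v)+\eps)$ if $L$ is large. Let $X_{t,k}$ correspond to the block with bottom left corner $((t+k)K,kmL)$. These blocks are disjoint, so the $X_{t,k}$ are independent. For every integer $0\le t\le\eps n/K$,
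$$
 H(n'K,n'mL)\le H\bigl((t+n')K,n'mL\bigr)\le\eps n+\sum_{k=0}^{n'-1}X_{t,k}.
$$
If the left side exceeds $n(\H_\z(v)+3\eps)$, then each of these sums exceeds its mean by $\eps n$. By Hoeffding's inequality and independence, this has probability at most $(e^{-c'n})^{\eps n/K}$. Finally, $H(mn+i,mn)$ differs from $H(n'K,n'mL)$ by at most $\eps n+O(L)$. As $\eps$ is arbitrary, the second claim follows.
\end{proof}

Near the two edges of the limit shape we need a finer bound. Let $R_j=\lambda_1+\dots+\lambda_j$ and $R'_j=\lambda'_1+\dots+\lambda'_j$.

\begin{lemma}\label{Lemma_edge}
There are $C,\eps_0>0$ such that for all $j,n\ge1$ and $0<\eps\le\eps_0$,
$$
 \EE^\z_n\,e^{\eps R_j}\le e^{n(jv_+\eps+Cj\eps^2+C\eps)},\qquad \EE^\z_n\,e^{\eps R'_j}\le e^{n(jv_-\eps+Cj\eps^2+C\eps)}.
$$
\end{lemma}
\begin{proof}
It suffices to bound the effect of one step $T_z$ from an arbitrary state. At the bond $(i,i+1)$ we say that the sweep \emph{carries} the current content of site $i$ and \emph{reads} the content of site $i+1$. After a jump it carries the same symbol as before. Otherwise it carries the symbol just read.

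Start at the bond where the $j$th particle from the right is read. The increment $U$ of $R_j$ is the number of right jumps minus the number of left jumps from then on, and exactly $j$ particles are read. Put
$$
 V(0)=1,\qquad V(1)=\frac{1-z}{1-ze^\eps},\qquad \vartheta=qze^{-\eps}+(1-qz)V(1)=1+\frac{(1-q)z}{1-z}\,\eps+O(\eps^2).
$$
Follow the quantity $e^{\eps U}V(\text{carried symbol})$ during the sweep. Reading a hole preserves its conditional expectation, because $ze^\eps V(1)+1-z=V(1)$. Reading a particle multiplies the conditional expectation by $1$ or by $\vartheta\ge1$. By Fatou's lemma, $\EE e^{\eps U}\le V(1)\vartheta^j$, which gives the first bound.

For $R'_j$, stop just before the $(j+1)$st hole from the left is read. The increment $U$ of $R_j'$ is the net number of right jumps until then, and exactly $j$ holes are read. Take
$$
 V(1)=1,\qquad V(0)=\frac{1-qz}{1-qze^{-\eps}},\qquad \vartheta=ze^\eps+(1-z)V(0)=1+\frac{(1-q)z}{1-qz}\,\eps+O(\eps^2).
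$$
The same argument, with particles and holes exchanged, gives $\EE e^{\eps U}\le\vartheta^j/V(0)$.
\end{proof}

\subsection{Proof of Proposition \ref{Proposition_comparison}}\label{Section_comparison}

Let $\tilde g=g\cdot\frac{1-qz}{1-z}$, $h=h^g$ and $\tilde h=h^{\tilde g}$. Lemma \ref{Lemma_D} with $x_1=q$ and $x_2=1$ gives
\begin{equation}\label{eq_smoothing}
 \tilde h(\lambda)=\sum_{\mu\subset\lambda}D(\lambda,\mu)\,h(\mu),\qquad D(\lambda,\mu)=\prod_{i:\ g_{i-1}=g_i+1}\bigl(1-q^{g_i+1}\bigr)\in[0,1].
\end{equation}
This weight is the interaction of Hall--Littlewood line ensembles \cite{CD}. By \eqref{eq_star}, $\tilde g$ is reduced. By Lemma \ref{Lemma_Harnack}, $T_z\tilde h=\tilde\Psi(z)\tilde h$ for $0<z<1$, so that
\begin{equation}\label{eq_expectations}
 \EE^\z_n\,\tilde h=\prod_l\tilde\Psi(z_l)^n,\qquad \EE^\w_n\,\tilde h=\prod_l\tilde\Psi(w_l)^n.
\end{equation}

From now on $v_\pm$ refer to the list $\w$. For $r\ge1$ put
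$$
 \H^{(r)}(v)=\max_\rho\bigl(\rho v+rJ_\w(\rho)\bigr),\qquad I_r=[-rv_-,rv_+].
$$
Then $\H^{(r)}(v)=v^+$ outside $I_r$, and $\H^{(r')}>\H^{(r)}$ on $I_r$ whenever $r'>r$. By assumption, there is $s>1$ with $J_\z\ge s^3J_\w$. So there is $\eta>0$ such that
\begin{equation}\label{eq_gaps}
 \H_\z\ge\H^{(s^2)}+2\eta\ \text{ on }I_{s^2},\qquad \H^{(s^2)}\ge\H_\w+\eta\ \text{ on }I_s.
\end{equation}
Define
$$
 \A_n=\bigl\{\mu:\ H_i(\mu)\le n\H^{(s^2)}(i/n)\text{ for all }i\bigr\},\qquad Z_n=\sum_{\mu\in\A_n}h(\mu).
$$
The set $\A_n$ is finite, contains $\varnothing$, and is closed under removing boxes. We compare both expectations in \eqref{eq_expectations} with $Z_n$.

\medskip
\noindent{\bf Lower bound for $\z$.} By Lemma \ref{Lemma_bulk} and \eqref{eq_gaps}, with $\PP^\z_n$--probability tending to $1$ we have $H_i(\lambda)\ge n\H^{(s^2)}(i/n)+\eta n$ for all $i\in nI_{s^2}$. Take such a $\lambda$ and any $\mu\in\A_n$. Then $g_i=H_i(\lambda)-H_i(\mu)$ is at least $\eta n$ on $nI_{s^2}$ and equals $d_i(\lambda)$ elsewhere. In particular, $\mu\subset\lambda$.

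To the left of $nI_{s^2}$ the sequence $g_i$ is nondecreasing, so it contributes no factors to \eqref{eq_smoothing}. To the right it is nonincreasing, so each factor $1-q^k$ appears there at most once. Hence
$$
 D(\lambda,\mu)\ge(1-q^{\eta n})^{O(n)}\prod_{k\ge1}(1-q^k).
$$
It follows that for some $c_0>0$ and all large $n$,
\begin{equation}\label{eq_lower}
 \EE^\z_n\,\tilde h\ge c_0Z_n.
\end{equation}

\medskip
\noindent{\bf Upper bound for $\w$.} Let $\lambda^{[j]}$ be $\lambda$ with its first $j$ rows and first $j$ columns removed, so that $d_i(\lambda^{[j]})=(d_i(\lambda)-j)^+$. Let $K$ be the least $j\ge0$ with $\lambda^{[j]}\in\A_n$. Under $\PP^\w_n$ we have $K\le\ell(\lambda)=O(n)$. By \eqref{eq_smoothing}, $\tilde h(\lambda^{[K]})\le Z_n$.

Fix $\eps>0$ and let $r=e^{-\eps}$. Since $B_r(\mu,(L,\mu))=r^L$, equation \eqref{eq_eigen} gives
$$
 \tilde h(L,\mu)\le\tilde g(r)\,e^{\eps L}\,\tilde h(\mu).
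$$
By Lemma \ref{Lemma_transpose}, the same holds for removing a column, with $\tilde g^*$ in place of $\tilde g$. Therefore
\begin{equation}\label{eq_hooks}
 \tilde h(\lambda)\le C_\eps^K\,e^{\eps(R_K+R'_K)}\,Z_n,\qquad C_\eps=\tilde g(r)\,\tilde g^*(r).
\end{equation}
The constant $C_\eps$ is finite for every $\eps>0$ because $\tilde g$ is reduced.

Suppose that $K\ge j\ge1$. Then $\lambda^{[j-1]}\notin\A_n$, so there is $i$ with $d_i(\lambda)\ge j$ and $H_i(\lambda)>n\H^{(s^2)}(i/n)$. There are three cases.
\begin{itemize}
 \item If $i\in nI_s$, then $H_i(\lambda)>n\H_\w(i/n)+\eta n$, by \eqref{eq_gaps}.
 \item If $i>sv_+n$, then $R_j\ge jsv_+n$.
 \item If $i<-sv_-n$, then $R'_j\ge jsv_-n$.
\end{itemize}
The first case has probability $O(e^{-cn^2})$ by Lemma \ref{Lemma_bulk}. By Lemma \ref{Lemma_edge} and Markov's inequality with exponent $\eps_1$, the other two have probability at most
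$$
 \exp\bigl(n(-j(s-1)v_\pm\eps_1+Cj\eps_1^2+C\eps_1)\bigr).
$$
Fix a small $\eps_1$ and recall that $K=O(n)$. We obtain constants $c_1>0$ and $j_0$, which do not depend on $\eps$, such that for large $n$
$$
 \PP^\w_n(K\ge j)\le e^{-c_1jn}\qquad\text{for all }j\ge j_0.
$$

For $3\eps\le\eps_0$, inequality \eqref{eq_hooks}, H\"older's inequality and Lemma \ref{Lemma_edge} give
$$
 \EE^\w_n\,\tilde h\le Z_n\sum_{j\ge0}C_\eps^j\,e^{C_1\eps jn}\,\PP^\w_n(K\ge j)^{1/3},
$$
where $C_1$ does not depend on $\eps$. If $C_1\eps<c_1/3$, the terms with $j\ge j_0$ sum to at most $1$ for large $n$. The other terms sum to $O(e^{C_1\eps j_0n})$. Combining this with \eqref{eq_lower} and \eqref{eq_expectations}, and taking $n$th roots, we get
$$
 \prod_l\tilde\Psi(w_l)\le e^{C_1\eps j_0}\prod_l\tilde\Psi(z_l).
$$
Letting $\eps\to0$ finishes the proof. \qed

\section{Proofs of Theorem \ref{Theorem_frozen} and Theorem \ref{Theorem_main}}

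Suppose first that $a<b+c$. By Theorem \ref{Theorem_extreme}, we have to show that there is no positive $f$ with $f(p)<\infty$. Assume that there is one. Either $\Delta<1$ or $b\ge a+c$.

If $\Delta<1$, then $q=1$. Divide \eqref{eq_first_order} by $h(\mu)>0$ and average over all $\mu$ in the $k\times k$ square. Each pair $\mu,\lambda$ in the square that differs by one box contributes $\frac{h(\lambda)}{h(\mu)}+\frac{h(\mu)}{h(\lambda)}\ge2$ to the sum of the left sides. The number of such pairs is $\sum_\mu\cor(\mu)$, and the average of $\cor(\mu)$ is $k/2$. Hence $f_1\ge(1-\Delta)k$ for every $k$, which is impossible.

If $b\ge a+c$, consider the configuration of $N$ rows in which the path from row $i$ turns once, in column $N+1-i$. It has $N(N-1)/2$ horizontal and as many vertical $b$--vertices, and no right turns. So
$$
 f(p)^N\ge F_\varnothing(p,\dots,p)\ge(qp^2)^{N(N-1)/2}=(b/a)^{N(N-1)}.
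$$
This fails for large $N$, because $b>a$. Theorem \ref{Theorem_frozen} is proved.

\medskip

Now let $a\ge b+c$. By Theorems \ref{Theorem_extreme} and \ref{Theorem_positive}, the extreme measures other than the frozen one are the $\Theta^{m,n}M_f$ with $f\in\F$ and $f(p)<\infty$. The function \eqref{eq_family} is holomorphic for $|z|<1/\alpha_1$. If $\alpha_1>1$, then $f(z)\ge\Pi_{\alpha_1}(z)\to\infty$ as $z\uparrow1/\alpha_1$. As $p<1$, the series $f$ converges at $p$ if and only if $\alpha_1<1/p$.

The measure $M_f$ satisfies \eqref{eq_Mf_intro}, whose left side is $G(z_1,\dots,z_k)$. If another Gibbs measure satisfies \eqref{eq_Mf_intro}, then letting $z_i\uparrow p$ shows that its rows are complete. It has the same generating function as $M_f$, so the two coincide.

It remains to recover the data from the measure. The integers $m$ and $n$ count the incomplete rows and columns, and $f$ is determined by \eqref{eq_Mf_intro}. By \eqref{eq_log},
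$$
 \ln\bigl((1-qz)f(z)\bigr)=\int\phi_z\,d\hat\nu,\qquad
 \hat\nu=\nu+\sum_i\mathrm{Leb}_{[1+q-q/\alpha_i,\ \alpha_i]}+\sum_i\mathrm{Leb}_{[1+q-\beta_i,\ q/\beta_i]}.
$$
The measure $\hat\nu$ is finite and compactly supported, and $f$ determines its moments. So $f$ determines $\hat\nu$. The intervals with $\alpha_i>1$ lie in $(1,\infty)$, and those with $\beta_i>1$ lie in $(-\infty,q)$. Hence $\nu$ is the restriction of $\hat\nu$ to $[q,1]$. If $\hat\nu$ charges $(1,\infty)$, then $\alpha_1$ is the right end of its support; otherwise all $\alpha_i=1$. Subtracting the corresponding interval and repeating, we find all the $\alpha_i$. The $\beta_i$ are found in the same way from the left end. This completes the proof of Theorem \ref{Theorem_main}.

\end{document}
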